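\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hc}{\dot H^{1/2}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[3D radial cubic NLS in $\dot H^{1/2}$]{Unconditional scattering for the radial defocusing cubic Schr\"odinger equation in $\dot H^{1/2}(\R^3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on $\R^3$, whose critical space is $\dot H^{1/2}$. We prove that all radial data in $\dot H^{1/2}$ give rise to global solutions that scatter, with spacetime bounds depending only on the critical norm of the data. No a priori bound on the solution is assumed, and both the mass and the energy may be infinite. The proof combines a long-time Strichartz estimate having an exponentially small error with a frequency-localized pseudoconformal law.
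\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the defocusing cubic nonlinear Schr\"odinger equation (NLS) in three space dimensions:
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=|u|^2u,\qquad u(0)=u_0.
\end{equation}
The rescaling
\begin{equation}\label{scaling}
u(t,x)\mapsto\lambda u(\lambda^2t,\lambda x)
\end{equation}
preserves both the equation and the $\Hc$-norm of the data. The critical regularity thus lies halfway between that of the mass and that of the energy, and no known conservation law controls it.

We first fix some terminology.

\begin{definition}[Solution]
A \emph{solution} on an interval $I$ is a function $u$ that lies in $C_t\Hc_x\cap L^5_{t,x}$ on each compact subinterval of $I$ and satisfies \eqref{nls} in Duhamel form. It is \emph{global} if $I=\R$.
\end{definition}

\begin{definition}[Scattering]
The \emph{scattering size} of $u$ on $I$ is $S_I(u):=\iint_{I\times\R^3}|u|^5\,dx\,dt$. A global solution \emph{scatters} if $e^{-it\Delta}u(t)$ has limits in $\Hc$ as $t\to\pm\infty$.
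\end{definition}

We prove the following theorem.

\begin{theorem}\label{thm:main}
Let $u_0\in\Hc(\R^3)$ be radial. Then the solution to \eqref{nls} is global and scatters. Moreover, there is a nondecreasing function $C:[0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{mainbound}
\|u\|_{L^\infty_t\Hc_x(\R\times\R^3)}+S_\R(u)\le C(\|u_0\|_{\Hc}).
\end{equation}
\end{theorem}

This is the radial case of the conjecture that \eqref{nls} scatters for all data in the critical space. To our knowledge, the scale-invariant bound \eqref{mainbound} is new even for Schwartz data.

For the nonlinearity $|u|^pu$ on $\R^3$, the critical regularity is $s_c=3/2-2/p$. Scattering for arbitrary data in $\dot H^{s_c}$ is known when $s_c=1$ \cite{Bou2,CKSTT2} and when $s_c=0$ \cite{Dod0}, where a conservation law bounds the critical norm. At other regularities, the main results take such a bound as a hypothesis. Kenig and Merle \cite{KM} proved that a solution to \eqref{nls} scatters \emph{provided} that it stays bounded in $\Hc$. Murphy obtained the analogous statement for $1/2<s_c\le3/4$ in \cite{Mur1}, and for radial solutions at the remaining positive regularities in \cite{Mur2}. For $s_c>1$ the hypothesis cannot be dropped in general, since radial solutions may blow up \cite{BCGS,MRRS}. Theorem~\ref{thm:main} shows that for radial solutions of the cubic equation the hypothesis always holds.

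Earlier unconditional results for \eqref{nls} ask more of the data. The theory below the energy space began with Bourgain \cite{Bou1}, and Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT1} proved scattering in $H^s$ for $s>4/5$. The range $s>1/2$ was reached by Dodson \cite{Dod1} for radial data, and recently by Su and Zhao \cite{SZ} in general; see also \cite{MMSZ} for other powers. These theorems use both extra regularity and finite mass. At the critical regularity, Dodson \cite{Dod2} and Shen and Wu \cite{SW} proved scattering under additional $L^1$-based hypotheses, which provide spatial localization. The counterpart of Theorem~\ref{thm:main} for the radial cubic wave equation is due to Dodson \cite{Dod3}.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
We take the local theory for granted; see \cite{Caz,CW,KM}.

\begin{theorem}[Local theory]\label{thm:lwp}
Each $u_0\in\Hc$ generates a unique solution $u$ on a maximal open interval $I$, which is radial if $u_0$ is. Furthermore:
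\begin{itemize}
\item On compact subintervals of $I$, $u$ depends continuously on $u_0$ in $C_t\Hc_x\cap L^5_{t,x}$.
\item If $S_{[0,\sup I)}(u)<\infty$, then $\sup I=\infty$ and $u$ scatters forward in time. Every element of $\Hc$ is the scattering state of a unique solution defined near $t=\infty$. The same holds backward in time.
\item If the initial datum or the scattering state is small in $\Hc$, then $u$ is global, and its $L^\infty_t\Hc_x\cap L^5_{t,x}$-norm is bounded by a multiple of that small norm.
\item If $u_0$ is a Schwartz function, then $u$ is global and smooth with values in the Schwartz space.
\end{itemize}
\end{theorem}

Our argument uses neither a Morawetz inequality nor the conditional theorem of \cite{KM}. As in \cite{Dod2}, the controlling quantity is the pseudoconformal energy of Ginibre and Velo \cite{GV},
\[
\|(x+2it\nabla)u(t)\|_{L^2}^2+2t^2\|u(t)\|_{L^4}^4 .
\]
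It is nonincreasing for $t>0$, while its scale-invariant size is $t^{3/2}$. When it is finite, the solution therefore becomes small. For data in $\Hc$ it is typically infinite, and our task is to truncate it.

Place the data at time $t=1$ and write $u(1)=e^{i\Delta}f$. A piece of $f$ at radius $R$ and frequency $k$ cannot reach the origin before time $\sim R/k$. At each time we set aside, as an explicit background, the pieces that have not yet arrived. We split the rest at a large radius $L$. The pieces with $R\le L$ carry finite pseudoconformal energy. After the pseudoconformal transformation, the pieces with $R>L$ become a small perturbation at frequencies $\gtrsim L$.

The critical norms of $f$ on dyadic shells are square summable. We may therefore choose $L$ so that the square of this norm at $|x|\sim L$ is $o(1/\log L)$. With $\ell$ a small multiple of $L/\log L$, we show that the truncated pseudoconformal energy stays $O(\ell t)$ until $t\sim\ell^2$. At that point it is small compared with $t^{3/2}$, and small-data theory applies.

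The difficulty is that the cutoff $L$ exceeds the nonlinear frequency $\ell$ only by a logarithm, whereas the number of local time scales that we must cross is a power of $L$. The transfer of energy across the cutoff must therefore be exponentially small in $L/\ell$. This is provided by Proposition~\ref{prop:lts}, a long-time Strichartz estimate in the sense of Dodson \cite{Dod0}. To prove it, we write the solution as a function analytic in a strip plus a remainder with global spacetime bounds. We integrate the incoming waves from the past and the outgoing waves from the future. This device goes back to Enss \cite{Enss}, and was used for radial NLS by Tao \cite{Tao} and by Killip, Tao, and Visan \cite{KTV}.

Section~\ref{sec:lemmas} collects notation and linear estimates. Section~\ref{sec:lts} contains the long-time Strichartz estimate. In Section~\ref{sec:pc} we deduce a frequency-localized pseudoconformal law, in the spirit of the almost conservation laws of \cite{Bou1,CKSTT1}. In Section~\ref{sec:data} we construct the background, and in Section~\ref{sec:proof} we prove Theorem~\ref{thm:main}.

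We close with the limits of the method. The non-radial conjecture is not settled here. Symmetry is used to turn an energy bound into the short-range decay $|u|^2\lesssim|x|^{-4/3}$, and to make the interaction with the background perturbative. We also do not treat the other powers with $0<s_c<1$. In three dimensions none of them is polynomial, so the analyticity argument does not apply.

\section{Notation and useful lemmas}\label{sec:lemmas}

\subsection{Some notation}
The notation $a\lesssim b$ means $a\le Cb$, and subscripts record what $C$ depends on. We write $F(u)=|u|^2u$, $\jb x=(1+|x|^2)^{1/2}$, and $\|\cdot\|_r=\|\cdot\|_{L^r_x}$. A function of $(t,x)$ is \emph{regular} if it is radial in $x$ and smooth in $t$ with values in the Schwartz space.

Fix a smooth radial $\varphi$ with $0\le\varphi\le1$, equal to $1$ on $\{|x|\le1\}$ and supported in $\{|x|\le11/10\}$. For any $K>0$, let $f_{\le K}=P_{\le K}f$ have symbol $\varphi(\xi/K)$, and let $f_{>K}=P_{>K}f=f-f_{\le K}$. We use the Bernstein inequalities without comment.

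\subsection{Basic harmonic analysis}
For radial $f$ on $\R^3$, let $f^\sharp(r):=rf(|r|)$, an odd function on $\R$. The map $f\mapsto f^\sharp$ is a constant multiple of an $L^2$-isometry. It intertwines $m(|\nabla|)$ with $m(|D|)$, where $D=-i\partial_r$.

\begin{lemma}[Radial Sobolev]
For radial $f$ and $0<\gamma\le1/2$,
\begin{align}
|x|\,|f(x)|&\lesssim_\gamma\|f\|_{\dot H^{1/2-\gamma}}^{1/2}\|f\|_{\dot H^{1/2+\gamma}}^{1/2},\label{rs1}\\
|x|^2|f(x)|^3&\lesssim\|f\|_4^2\|\nabla f\|_2,\label{rs2}\\
\|f\|_6&\lesssim\|\jb x^{-2/3}f\|_{H^1}.\label{rs3}
\end{align}
\end{lemma}

\begin{proof}
The right side of \eqref{rs1} bounds the $L^1$-norm of the Fourier transform of $f^\sharp$. For \eqref{rs2}, integrate $\partial_r|f|^3$ from $|x|$ to infinity. For \eqref{rs3}, put $g=\jb x^{-2/3}f$ and apply \eqref{rs1} in $\|f\|_6^6\lesssim\|g\|_6^6+\||x|g\|_\infty^4\|g\|_2^2$.
\end{proof}

\begin{lemma}[Dyadic shells]\label{lem:shells}
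For $R\in2^{\mathbb Z}$, let $f^R:=[\varphi(x/R)-\varphi(2x/R)]f$ and $c_R:=\|f^R\|_{\Hc}$. Then
\[
\sum_Rc_R^2\lesssim\|f\|_{\Hc}^2,\qquad\|f^R\|_2\lesssim R^{1/2}c_R,\qquad\|xf^R\|_{\Hc}\lesssim Rc_R.
\]
Also, $\|\chi(x/R)f\|_{\Hc}\lesssim_\chi\|f\|_{\Hc}$ for any $\chi\in C_c^\infty(\R^3)$.
\end{lemma}

\begin{proof}
The first and last bounds hold in $L^2$ and, by Hardy's inequality, in $\dot H^1$. They follow in $\Hc$ by interpolation. The second bound follows from H\"older and $\Hc\subset L^3$. The third is a case of the last.
\end{proof}

Given $M>0$, set $\omega(x):=M\jb{Mx}^{-2/3}$ and define
\[
\|f\|_Z:=\|f\|_6+\|\omega f\|_2,\qquad Z':=L^{6/5}+\omega L^2,\qquad Y:=L^3+\omega L^\infty,
\]
together with $X(I):=L^\infty_tL^2_x\cap L^2_tZ$ on $I\times\R^3$. H\"older's inequality gives
\begin{equation}\label{holder}
\|fg\|_2\lesssim\|f\|_Y\|g\|_Z,\qquad\|f_1f_2g\|_{Z'}\lesssim\|f_1\|_Y\|f_2\|_Y\|g\|_Z.
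\end{equation}
We have $\omega\in A_1$ and $\omega^{\pm2}\in A_2$. Hence the multipliers $m(\xi/K)$ with $m\in C_c^\infty$ are bounded on all of these spaces, uniformly in $K$ and $M$. The Riesz transforms are bounded on $Z$.

\subsection{Strichartz estimates}
We use the Strichartz estimates including the endpoint \cite{KT}. We also use the one-dimensional smoothing estimates of \cite{KPV}:
\begin{equation}\label{kpv}
\begin{gathered}
\||D|^{1/2}e^{it\partial_r^2}\psi\|_{L^\infty_rL^2_t}\lesssim\|\psi\|_2,\\
\Big\|\partial_r\int_{t_0}^te^{i(t-s)\partial_r^2}\phi(s)\,ds\Big\|_{L^\infty_rL^2_t}\lesssim\|\phi\|_{L^1_rL^2_t}.
\end{gathered}
\end{equation}

\begin{lemma}[Strichartz and smoothing]\label{lem:str}
Let $u$ be a radial solution to $(i\partial_t+\Delta)u=G$ on $I\ni t_0$. For $K\ge M$,
\[
\|u_{>K}\|_{X(I)}\lesssim\|u_{>K}(t_0)\|_2+\|G_{>K}\|_{L^1_tL^2_x+L^2_tZ'}.
\]
\end{lemma}

\begin{proof}
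By scaling we take $M=1$. The homogeneous estimate follows from Strichartz and \eqref{kpv}, since $\jb r^{-2/3}\in L^2(\R)$. By Minkowski's inequality and duality, it gives all the bounds involving $L^1_tL^2_x$ or $L^\infty_tL^2_x$.

Let $\mathcal D$ be the Duhamel operator composed with $P_{>1/2}$, acting on radial functions. It maps $L^2_tL^{6/5}_x$ to $L^2_tL^6_x$. The kernel of $\partial_r^{-1}P_{>1/2}$ is integrable, so \eqref{kpv} gives
\[
\|\jb x^{-2/3}\mathcal DG\|_{L^2_tH^1_x}\lesssim\|\jb x^{2/3}G\|_{L^2_{t,x}}.
\]
By \eqref{rs3}, $\mathcal D$ therefore maps $L^2_t(\omega L^2)$ to $L^2_tZ$. The remaining bound $\|\omega\mathcal DG\|_{L^2_{t,x}}\lesssim\|G\|_{L^2_tL^{6/5}_x}$ follows by duality.
\end{proof}

It is convenient to measure solutions in the scale-invariant norm $L^8_tL^4_x$, which interpolates between $L^5_{t,x}$ and $L^\infty_tL^3_x$. In particular, $\|e^{it\Delta}f\|_{L^8_tL^4_x}\lesssim\|f\|_{\Hc}$. The next lemma is standard; compare \cite{Kato}.

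\begin{lemma}\label{lem:84}
Let $u$ be a solution to \eqref{nls} on $I\ni t_0$. All spacetime norms below are taken over $I\times\R^3$.
\begin{itemize}
\item[(i)] If $\|u\|_{L^8_tL^4_x}\le A$, then $\|u\|_{L^\infty_t\Hc_x\cap L^5_{t,x}}\lesssim_A\|u(t_0)\|_{\Hc}$.
\item[(ii)] There is an absolute $\beta_0>0$ such that $\|e^{i(t-t_0)\Delta}u(t_0)\|_{L^8_tL^4_x}\le\beta_0$ implies $\|u\|_{L^8_tL^4_x}\le2\beta_0$.
\item[(iii)] If $\|\tilde u\|_{L^8_tL^4_x}\le A$ and
\[
\|u(t_0)-\tilde u(t_0)\|_{\Hc}+\|(i\partial_t+\Delta)\tilde u-F(\tilde u)\|_{L^{8/3}_tL^{4/3}_x}
\]
is sufficiently small in terms of $A$, then $\|u\|_{L^8_tL^4_x}\le A+1$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), subdivide $I$ and combine Strichartz with the product estimate
\[
\||\nabla|^{1/2}F(u)\|_{L^{8/5}_tL^{4/3}_x}\lesssim\|u\|_{L^8_tL^4_x}^2\||\nabla|^{1/2}u\|_{L^{8/3}_tL^4_x}.
\]
By the dispersive estimate and Hardy--Littlewood--Sobolev, the Duhamel operator maps $L^{8/3}_tL^{4/3}_x$ to $L^8_tL^4_x$. A continuity argument then gives (ii). For (iii), split $I$ into $O(1+A^8)$ intervals on which $\tilde u$ is small, and run the continuity argument for $u-\tilde u$ on each in turn, always starting the Duhamel formula at $t_0$.
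\end{proof}

\subsection{The pseudoconformal transformation}
For $t>0$ put $\tau=-1/t$ and
\[
(\T u)(\tau,x):=t^{3/2}e^{-it|x|^2/4}u(t,tx).
\]
Then $\T$ maps free solutions to free solutions. If $u$ solves \eqref{nls}, then $U=\T u$ solves
\begin{equation}\label{pcnls}
(i\partial_\tau+\Delta)U=|\tau|F(U).
\end{equation}
A change of variables and the explicit kernel of $e^{it\Delta}$ show that
\begin{equation}\label{Tnorms}
\begin{gathered}
\|\T u(\tau)\|_r=t^{3/2-3/r}\|u(t)\|_r,\\
\|m(|\nabla|)\T(e^{it\Delta}g)(\tau)\|_2=\|m(|x|/2)g\|_2.
\end{gathered}
\end{equation}
The scaling \eqref{scaling} acts on $U$ by $U\mapsto\lambda^{-2}U(\tau/\lambda^2,x/\lambda)$.

\section{Long-time Strichartz estimates}\label{sec:lts}

In this section we bound the high frequencies of a solution in $X(I)$ on exponentially long intervals.

\begin{proposition}[Long-time Strichartz estimate]\label{prop:lts}
There is an absolute $\eta_0>0$ with the following property. Let $I=[t_1,t_2]$, let $|\mu(t)|\le1$, and let $V$ be a regular solution to
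\[
(i\partial_t+\Delta)V=\mu(t)F(V)+e
\]
on $I$. Suppose that for some $M>0$ and $\eta\le\eta_0$,
\begin{equation}\label{ltshyp}
\sup_{t\in I}\Big\{M^{-1/2}\|\nabla V_{\le M}\|_2+M^{-1/4}\|V_{\le M}\|_4+\|V_{>M}\|_3\Big\}\le\eta.
\end{equation}
Then $\|V\|_{L^\infty_tY}\lesssim\eta$, and for $N\ge2M$,
\begin{equation}\label{lts}
\begin{split}
N\|V_{>N}\|_{X(I)}\lesssim{}&\sup_{M\le K\le N}K\big(\|V_{>K}\|_{L^\infty_tL^2_x}+\|e_{>K}\|_{L^1_tL^2_x}\big)\\
&+M^{1/2}(1+M^2|I|)^{1/2}\exp\big(-\tfrac N{2M}\big).
\end{split}
\end{equation}
\end{proposition}

The statement is invariant under \eqref{scaling}, so we take $M=1$ for the rest of the section. By \eqref{rs2} and Bernstein,
\begin{equation}\label{shortrange}
|V_{\le1}(t,x)|\lesssim\eta\jb x^{-2/3},
\end{equation}
which already gives $\|V\|_{L^\infty_tY}\lesssim\eta$.

\subsection{Incoming and outgoing waves}
Fix a real odd function $\theta$ on $\R$ with $\theta(\pm\infty)=\pm1$, such that $\theta'$ is a Schwartz function with Fourier support in $[-\frac14,\frac14]$. Then $\theta$ is entire. For each real $y$, the functions $\theta(r+iy)-\sgn r$ and $\theta'(r+iy)$ decay rapidly in $r$. Define operators on radial functions by
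\[
(\Pi^\pm f)^\sharp:=\tfrac12\big(1\pm\theta(r)\sgn D\big)f^\sharp,
\]
so that $\Pi^++\Pi^-$ is the identity. Equivalently,
\[
\Pi^\pm f=\tfrac12f\mp\tfrac i2\tfrac{\theta(|x|)}{|x|}(1+x\cdot\nabla)|\nabla|^{-1}f.
\]
The second formula shows that $\Pi^\pm P_{>1/2}$ is bounded on $L^2$ and on $Z$. The first shows that $\Pi^\pm$ moves frequencies by at most $1/4$, so that
\begin{equation}\label{shift}
P_{>K}\Pi^\pm=P_{>K}\Pi^\pm P_{>K/2}\qquad\text{for }K\ge1.
\end{equation}

We will use the two-sided Duhamel operator
\[
\K G(t):=-i\Pi^-\int_{t_1}^te^{i(t-s)\Delta}G_{>1}(s)\,ds+i\Pi^+\int_t^{t_2}e^{i(t-s)\Delta}G_{>1}(s)\,ds.
\]
The point is that $\K$ obeys an $L^\infty_t$-estimate whose constant does not depend on $|I|$. Let $\A$ be the space of radial functions with norm
\[
\|f\|_\A:=\|e^{|\nabla|}f\|_{H^1}\sim\sum_\pm\|f^\sharp(\cdot\pm i)\|_{H^1(\R)}.
\]
Here $f^\sharp(\cdot+iy)=e^{-yD}f^\sharp$ is the holomorphic extension of $f^\sharp$ to the strip $|y|<1$, or its boundary value when $y=\pm1$.

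\begin{lemma}\label{lem:K}
Let $G$ be radial, let $\phi=G^\sharp$, and suppose $e^{|D|}\partial_r\phi\in L^\infty_tL^2_r$. Then
\[
\|\K G\|_{L^\infty_t\A}\lesssim\sum_\pm\|\jb r^{4/3}\partial_r\phi(t,r\pm i)\|_{L^\infty_tL^2_r}.
\]
\end{lemma}

\begin{proof}
Let $m$ be smooth, supported in $[1,\infty)$, and bounded together with all of its derivatives. Let $q$ be bounded on $\R$, with $|q(r)|\lesssim\jb r^{-2}$ for $r\ge0$. We claim that
\begin{equation}\label{prop}
\|q\,e^{it\partial_r^2}m(D)g\|_2\lesssim\jb t^{-4/3}\|\jb r^{4/3}g\|_2\qquad\text{for }t\ge0.
\end{equation}
We may assume $t\ge1$. The part of $g$ in $\{|r'|\ge t/2\}$ is acceptable because of the weight, and the region $\{r\ge t\}$ is acceptable because of the decay of $q$. If $r\le t$ and $|r'|\le t/2$, then
\[
|r-r'-2t\xi|\gtrsim t\xi+|r-r'|\qquad\text{for }\xi\ge1.
\]
Integration by parts in $\xi$ bounds the kernel of $e^{it\partial_r^2}m(D)$ there by $C(t+|r-r'|)^{-10}$. This proves \eqref{prop}.

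On the line $y=\pm1$, the operator $\Pi^-$ acts as $\frac12(1-\theta(r+iy)\sgn D)$. For positive frequencies we apply \eqref{prop} with $g=\partial_r\phi(s,\cdot+iy)$. We take $q$ to be $1-\theta(\cdot+iy)$ or its derivative, and $m$ to be $(1-\varphi(\xi))1_{\xi>0}$ or this symbol divided by $\xi$. Negative frequencies are handled by reflection in $r$, and the term with $\Pi^+$ by reversing time. Since $\jb t^{-4/3}$ is integrable, the lemma follows.
\end{proof}

\subsection{The analytic part of the solution}

\begin{lemma}\label{lem:analytic}
If $\eta_0$ is small enough, there is $a=V_{\le1}+\alpha$ with
\[
\alpha=\K(\mu F(a))\qquad\text{and}\qquad\|\alpha\|_{L^\infty_t\A}\le\eta.
\]
\end{lemma}

\begin{proof}
For $\psi$ odd and holomorphic in the strip, put
\[
[\psi]:=\sup_{|y|\le1}\Big\{\|\psi'(\cdot+iy)\|_2+\|\jb r^{-1}\psi(\cdot+iy)\|_2+\|\jb r^{-1/3}\psi(\cdot+iy)\|_\infty\Big\}.
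\]
Clearly $[\alpha^\sharp]\lesssim\|\alpha\|_\A$. We also have $[V_{\le1}^\sharp]\lesssim\eta$. Indeed, on the real line this follows from \eqref{ltshyp}, Hardy's inequality, and \eqref{shortrange}. As $V_{\le1}^\sharp$ is band-limited, its values on the other lines are obtained by convolution with a bounded family of Schwartz functions.

Write $\psi^*(\zeta)=\overline{\psi(\bar\zeta)}$. If $\psi_j=f_j^\sharp$, then $(f_1f_2\overline{f_3})^\sharp$ extends to
\[
\phi(\zeta)=\zeta^{-2}\psi_1(\zeta)\psi_2(\zeta)\psi_3^*(\zeta).
\]
This is holomorphic in the strip because $\psi_j(0)=0$. Away from $\zeta=0$, we estimate each term of $\phi'$ by bounding two undifferentiated factors $\psi_j/\zeta$ by $C[\psi_j]\jb r^{-2/3}$. Thus $\phi'$ is bounded in $L^2$ on horizontal lines, so $e^{|D|}\phi'\in L^2$ by the Paley--Wiener theorem, and
\[
\|\jb r^{4/3}\phi'(r\pm i)\|_2\lesssim[\psi_1][\psi_2][\psi_3].
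\]
By Lemma~\ref{lem:K}, on the ball of radius $\eta$ in $L^\infty_t\A$ the map $\alpha\mapsto\K(\mu F(V_{\le1}+\alpha))$ has size $O(\eta^3)$ and Lipschitz constant $O(\eta^2)$. It therefore has a fixed point there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lts}]
Let $\Gamma_0$ denote the supremum in \eqref{lts}. We apply $\Pi^-$ to the Duhamel formula based at $t_1$, and $\Pi^+$ to the one based at $t_2$. This gives $V_{>1}=h+\K(\mu F(V))$, where
\[
h:=\Pi^-e^{i(t-t_1)\Delta}V_{>1}(t_1)+\Pi^+e^{i(t-t_2)\Delta}V_{>1}(t_2)+\K e.
\]
By Lemma~\ref{lem:str} and \eqref{shift},
\[
\|h\|_X+\sup_{1\le K\le N}K\|h_{>K}\|_X\lesssim\Gamma_0.
\]

Take $a$ from Lemma~\ref{lem:analytic} and set $b:=V-a$. Then
\begin{equation}\label{beq}
b=h+\K\big(\mu[F(a+b)-F(a)]\big).
\end{equation}
We have $\|a\|_{L^\infty_tY}+\|b\|_{L^\infty_tY}\lesssim\eta$. Since $a_{>K}=\alpha_{>K}$ for $K\ge2$, we also have $\|a_{>K}\|_{L^\infty_tY}\lesssim\eta\exp(-K)$ for all $K>0$. The quantity
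\[
\Gamma:=\|b\|_X+\sup_{1\le K\le N}K\|b_{>K}\|_X
\]
is finite, as $b\in L^\infty_tH^1_x$.

Each term of $F(a+b)-F(a)$ contains a factor $b$, so \eqref{holder} bounds its $L^2_tZ'$-norm by $C\eta^2\Gamma$. After we apply $P_{>K/2}$, at least one factor must have frequency $>K/8$. Hence, for $1\le K\le N$,
\[
\|P_{>K/2}[F(a+b)-F(a)]\|_{L^2_tZ'}\lesssim\eta^2\big(\|b_{>K/8}\|_X+\exp(-\tfrac K8)\|b\|_X\big)\lesssim\eta^2K^{-1}\Gamma.
\]
Now \eqref{beq}, \eqref{shift}, and Lemma~\ref{lem:str} give $\Gamma\lesssim\Gamma_0+\eta^2\Gamma$, so $\Gamma\lesssim\Gamma_0$. Finally,
\[
N\|a_{>N}\|_X\lesssim N(1+|I|)^{1/2}\|\alpha_{>N}\|_{L^\infty_tH^1_x}\lesssim(1+|I|)^{1/2}\exp(-\tfrac N2).
\]
Adding the bounds for $a$ and $b$ proves \eqref{lts}.
\end{proof}

\section{A frequency-localized pseudoconformal law}\label{sec:pc}

In this section we control solutions to \eqref{pcnls} for $1\le t\le B$, where $B$ is a large constant. Let $\eta>0$ be small, and let $\ell$ and $L$ satisfy
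\begin{equation}\label{gap}
\ell\ge1,\qquad L\ge\eta^{-5}\ell\log(2\ell).
\end{equation}
For $t\ge1$ we define the norm
\begin{equation}\label{norm}
\|G\|_{(t)}:=\max\bigg\{\frac{\|G\|_2}{(\ell t)^{1/6}},\ \frac{\|\nabla G_{\le L}\|_2}{(\ell t)^{1/2}},\ \frac{\|G_{\le L}\|_4}{(\ell t^2)^{1/4}},\ \frac{L\|G_{>L}\|_2}{(\ell t)^{1/2}},\ \frac{\|G_{>L}\|_{\Hc}}{\eta t^{1/2}}\bigg\}.
\end{equation}
Note that
\begin{equation}\label{compare}
t^{-1/2}\|G\|_{(1)}\le\|G\|_{(t)}\le t^{-1/6}\|G\|_{(1)}.
\end{equation}

\begin{proposition}[Frequency-localized pseudoconformal law]\label{prop:pc}
There is an absolute $C_0$ such that for every sufficiently large $B$, there is $\eta=\eta(B)\in(0,1)$ with the following property. Assume \eqref{gap}. Let $V,W,E$ be regular on $[-1,-1/B]$, with
\[
(i\partial_\tau+\Delta)V=|\tau|F(V+W)+E.
\]
Suppose that $W$ vanishes for $|x|\le\ell^{1/3}/(8B)$ and that
\begin{equation}\label{Whyp}
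|W|\le\eta|x|^{-9/10},\qquad|\nabla W|\le\eta|x|^{1/10},\qquad\|E\|_{L^\infty_\tau H^1_x}\le\eta.
\end{equation}
If $\|V(-1)\|_{(1)}\le1$, then
\begin{equation}\label{pcconc}
\|V(-1/t)\|_{(t)}\le C_0t^{-1/6}\qquad\text{for }1\le t\le B,
\end{equation}
and $\|V+W\|_{L^8_\tau L^4_x}\lesssim_B\ell^{1/4}$.
\end{proposition}

We argue by continuity. It suffices to prove \eqref{pcconc} on any interval $J=[-1,\tau_1]\subset[-1,-1/B]$ on which
\begin{equation}\label{boot}
\sup_{\tau\in J}\|V(\tau)\|_{(1)}\le B.
\end{equation}
Indeed, by \eqref{compare}, the bound \eqref{pcconc} improves the right side of \eqref{boot} to $C_0B^{1/3}\le B/2$.

For the rest of this section we assume \eqref{boot} and take spacetime norms over $J\times\R^3$; note that $|J|\le1$. \emph{Implicit constants may depend on $B$}, but not on $\eta,\ell,L$. The letter $C$ without a subscript denotes an absolute constant. We define the spaces $X,Y,Z$ with $M:=\eta^{-4}\ell$, and we write
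\[
v:=V_{\le L},\qquad z:=V_{>L},\qquad A_K:=\|V_{>K}\|_{X(J)}.
\]
We regard the equation as $(i\partial_\tau+\Delta)V=|\tau|F(V)+e$, where $e=e_1+e_2$ and
\begin{align*}
e_1&:=|\tau|[F(v+W)-F(v)]+E,\\
e_2&:=|\tau|[F(V+W)-F(V)-F(v+W)+F(v)].
\end{align*}

\begin{lemma}[Interaction with the background]\label{lem:e}
Uniformly on $J$,
\begin{equation}\label{e1}
\|e_1\|_2\lesssim\eta\ell^{1/6},\qquad\|e_1\|_4\lesssim\eta\ell^{1/4},\qquad\|\nabla e_1\|_2\lesssim\eta\ell^{1/2}.
\end{equation}
Moreover, for $K\ge L$,
\begin{equation}\label{e2}
\|e_2\|_{L^1_\tau L^2_x}\lesssim\eta A_L,\qquad\|P_{>K}e_2\|_{L^1_\tau L^2_x}\lesssim\eta A_{K/8}+\eta\big(\tfrac LK\big)^{9/10}A_L.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{rs1} with $\gamma=1/2$, applied to $v$ and to $|\nabla v|$, we have $|x||v|\lesssim\ell^{1/3}$ and $|x||\nabla v|\lesssim(L\ell)^{1/2}$. On the support of $W$ it follows that
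\begin{equation}\label{onW}
\begin{gathered}
|v|+|W|\lesssim(\ell^{1/3}/|x|)^{9/10}\lesssim1,\qquad|\nabla v|\lesssim L,\\
|\nabla W|(|v|+|W|)\lesssim\eta\ell^{1/30}.
\end{gathered}
\end{equation}
Consequently,
\begin{align*}
|F(v+W)-F(v)|&\lesssim\eta|v|+\eta\jb x^{-27/10},\\
|\nabla[F(v+W)-F(v)]|&\lesssim\eta|\nabla v|+\eta\ell^{1/30}|v|+\eta\jb x^{-17/10},
\end{align*}
and \eqref{e1} follows from \eqref{boot}.

Up to conjugation, $e_2$ is a sum of terms $cz$, with $c=Wv$ or $c=W^2$, and of terms $Wz^2$. We have $\|c\|_\infty+\|W\|_\infty\lesssim\eta$ and $\|z^2\|_2\le\|z\|_3\|z\|_6\lesssim\|z\|_6$. This gives the first bound in \eqref{e2}.

For the second bound, one of the factors $z$, $c$, $W$ must have frequency $>K/8$. If it is $z$, the same argument gives $\eta A_{K/8}$. Otherwise we use the smoothness of the coefficients. By \eqref{onW}, $\|\nabla c\|_\infty\lesssim\eta L$. By \eqref{Whyp}, $W$ is H\"older continuous of order $9/10$ on $\R^3$ with constant $O(\eta)$. Thus
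\[
\|c_{>K/8}\|_\infty+\|W_{>K/8}\|_\infty\lesssim\eta(L/K)^{9/10},
\]
which completes the proof.
\end{proof}

\begin{lemma}[High frequency control]\label{lem:high}
If $\eta$ is small depending on $B$, then $\|V\|_{L^\infty_\tau Y}\lesssim\eta$ and
\begin{equation}\label{high1}
A_{L/32}\lesssim\ell^{1/2}L^{-1}.
\end{equation}
Furthermore, with absolute constants,
\begin{equation}\label{high2}
A_L\le C\ell^{1/2}L^{-1},\qquad\sum_{K=L,2L,4L,\dots}KA_K^2\le C\eta^2.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{boot}, $\|V_{>M}\|_{\Hc}\lesssim(\ell/M)^{1/2}+\eta\lesssim\eta$. Hence the left side of \eqref{ltshyp} is $O(\eta)$, and Proposition~\ref{prop:lts} applies with $N=L/32$. For $M\le K\le L$, \eqref{boot} and Lemma~\ref{lem:e} give
\[
K\big(\|V_{>K}\|_{L^\infty_\tau L^2_x}+\|e_{>K}\|_{L^1_\tau L^2_x}\big)\lesssim\ell^{1/2}+\eta LA_{L/32}.
\]
By \eqref{gap}, the last term in \eqref{lts} is at most a multiple of
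\[
(\eta^{-4}\ell)^{3/2}(2\ell)^{-1/(64\eta)}\le1.
\]
This is the only place where the logarithm in \eqref{gap} is needed. We absorb the term $\eta LA_{L/32}$ and obtain \eqref{high1}.

Now let $K\ge L$. By \eqref{holder}, $\|P_{>K}F(V)\|_{L^2_\tau Z'}\lesssim\eta^2A_{K/8}$. Lemma~\ref{lem:str}, Lemma~\ref{lem:e}, and \eqref{high1} then give
\[
A_K\le C\|V_{>K}(-1)\|_2+C_B\eta\big[A_{K/8}+(L/K)^{9/10}\ell^{1/2}L^{-1}\big].
\]
Taking $K=L$ and using \eqref{high1} proves the first part of \eqref{high2}. Next we square, multiply by $K$, and sum over $K=2^jL$ with $j\ge0$. Since
\begin{equation}\label{besov}
\sum_KK\|G_{>K}\|_2^2\sim\|G_{>L}\|_{\Hc}^2
\end{equation}
with absolute constants, we find
\[
\sum_KKA_K^2\le C\eta^2+C_B\eta^2\Big(\sum_KKA_K^2+\frac\ell L\Big).
\]
The sum is finite because $V$ is regular, and $\ell/L\le2\eta^5$. This proves the second part of \eqref{high2}.
\end{proof}

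\begin{proof}[Proof of Proposition~\ref{prop:pc}]
We first estimate the mass. By Lemmas~\ref{lem:e} and~\ref{lem:high}, for $\eta$ small,
\begin{equation}\label{mass}
\|V(\tau)\|_2\le\|V(-1)\|_2+\|e\|_{L^1_\tau L^2_x}\le2\ell^{1/6}.
\end{equation}

Next we consider the truncated pseudoconformal energy
\[
H(\tau):=\tfrac12\|\nabla v\|_2^2+\tfrac{|\tau|}4\|v\|_4^4,
\]
which satisfies $H(-1)\le\ell$. Put
\[
Q:=-\Delta v+|\tau|F(v),\qquad\mathcal C:=P_{\le L}F(V)-F(v).
\]
Then $i\partial_\tau v=Q+|\tau|\mathcal C+e_{\le L}$. As $|\tau|$ is decreasing,
\begin{equation}\label{dH}
H'\le|\jb{Q,e_{\le L}}|+|\jb{Q,\mathcal C}|.
\end{equation}

For the first term we use \eqref{e1} and the bound $\|e_2\|_{L^1_\tau L^2_x}\lesssim\eta\ell^{1/2}L^{-1}$. With Bernstein and $L\ge\ell$, these give
\[
\int_J|\jb{Q,e_{\le L}}|\,d\tau\lesssim\ell^{1/2}\|\nabla e_{\le L}\|_{L^1_\tau L^2_x}+\ell^{3/4}\|e_{\le L}\|_{L^1_\tau L^4_x}\lesssim\eta\ell.
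\]

For the second term we write
\[
\jb{Q,\mathcal C}=\jb{Q_{>L/8},\mathcal C}+\jb{Q_{\le L/8},F(V)-F(v)}.
\]
Every term of $\mathcal C=P_{\le L}[F(V)-F(v)]-P_{>L}F(v)$ has a factor of frequency $>L/8$. So \eqref{holder} gives $\|\mathcal C\|_{L^2_\tau Z'}\lesssim\eta^2A_{L/32}$. Every term of $P_{>L/8}F(v)$ has a factor of frequency $>L/32$, and $\|v\|_\infty\lesssim(L\ell)^{1/2}\le L$. So $\|Q_{>L/8}\|_{L^2_\tau Z}\lesssim L^2A_{L/32}$.

Every term of $F(V)-F(v)$ contains a factor $z$. Such a term is orthogonal to $Q_{\le L/8}$ unless a second factor has frequency $>L/8$. We place these two factors in $L^2_\tau Z$ and the third in $L^\infty_\tau Y$, and we use $\|Q_{\le L/8}\|_{L^\infty_\tau Y}\lesssim\eta L^2$. Altogether, by \eqref{high1},
\[
\int_J|\jb{Q,\mathcal C}|\,d\tau\lesssim\eta^2L^2A_{L/32}^2\lesssim\eta^2\ell.
\]

For $\eta$ small, \eqref{dH} now yields $H\le2\ell$ on $J$. In terms of $t=-1/\tau$,
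\[
\|\nabla v\|_2^2\le4\ell\qquad\text{and}\qquad\|v\|_4^4\le8\ell t.
\]
Together with \eqref{mass}, \eqref{high2}, and \eqref{besov}, this proves \eqref{pcconc} with an absolute $C_0$ and closes the continuity argument.

It remains to prove the $L^8_\tau L^4_x$-bound. We have $\|v\|_4+\|W\|_4\lesssim\ell^{1/4}$. The space $X$ embeds in $L^8_\tau L^{12/5}_x$ by interpolation. Hence the Littlewood--Paley inequality and Bernstein give $\|z\|_{L^8_\tau L^4_x}^2\lesssim\sum_KKA_K^2\lesssim1$.
\end{proof}

\section{Construction of the background}\label{sec:data}

We now fix $B$ to be a large power of $4$, such that
\[
\beta:=(C_0+1)B^{-1/6}
\]
is at most $1/2$ and is sufficiently small compared with the constant $\beta_0$ of Lemma~\ref{lem:84}. We also fix $\eta=\eta(B)$. In this section, implicit constants may depend on $B$ and $\eta$.

\begin{definition}\label{def:good}
Let $f\in\Hc$, with $c_R$ as in Lemma~\ref{lem:shells}, and let $0<\eps<1$. A pair $(\ell,L)$ satisfying \eqref{gap} is \emph{$\eps$-good} for $f$ if
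\begin{align}
\sum_Rc_R^2\min\{1,R\ell^{-1/3}\}&<\eps^2,\label{good1}\\
\sum_Rc_R\min\{R,L^2/R\}^{1/2}&<\eps\ell^{1/2}.\label{good2}
\end{align}
\end{definition}

\begin{lemma}[Choice of the radius]\label{lem:pigeon}
For every $f\in\Hc$ and every $\eps\in(0,1)$, there are $\eps$-good pairs with $\ell$ arbitrarily large.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:shells} and Young's inequality, the numbers
\[
d_L:=\sum_Rc_R\min\{R/L,L/R\}^{1/2}
\]
are square summable over dyadic $L$. Since the harmonic series diverges, there are arbitrarily large $L$ with $d_L^2\log(2L)<\eps^2\eta^5$. For such $L$ put $\ell:=\eta^5L/\log(2L)$. Then \eqref{gap} and \eqref{good2} hold. So does \eqref{good1} once $L$ is large, by dominated convergence.
\end{proof}

\begin{lemma}[The background]\label{lem:W}
Let $f\in C_c^\infty(\R^3)$ be radial with $\|f\|_{\Hc}\le A$, where $A\ge1$. Let $(\ell,L)$ be $\eps$-good for $f$, with $\eps$ sufficiently small depending on $A$. Then there is a regular $W$ on $[-1,-1/B]$ such that $W$ and $E:=-(i\partial_\tau+\Delta)W$ satisfy the hypotheses of Proposition~\ref{prop:pc}, and
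\begin{equation}\label{Wapprox}
\sup_{-1\le\tau\le-1/B}\|\T(e^{it\Delta}f)(\tau)-W(\tau)\|_{(1)}\le\tfrac12.
\end{equation}
\end{lemma}

\begin{proof}
Let $R_0$ be the dyadic number in $[\ell^{1/3},2\ell^{1/3})$, and let $k_R:=R/(64B)$. We decompose $f=g_0+g_1+w$, where
\[
g_0:=\varphi(x/R_0)f,\qquad g_1:=\sum_{R>R_0}P_{>k_R}f^R,\qquad w:=\sum_{R>R_0}P_{\le k_R}f^R.
\]
The sums are finite. For $R>R_0$ we have $k_R\gtrsim1$, and $c_R\le\eps$ by \eqref{good1}.

We first estimate $w_R:=e^{it\Delta}P_{\le k_R}f^R$ for $1\le t\le B$. The function $f^R$ is supported in $\{R/2\le|x|\le11R/10\}$ and has $\|f^R\|_1\lesssim\eps R^2$. On the Fourier support of $w_R$ we have $2t|\xi|\le R/16$. Nonstationary phase therefore gives
\begin{equation}\label{off}
|\nabla^jw_R(t,x)|\lesssim\eps(R+|x|)^{-10}\qquad\text{for }|x|\notin[R/4,2R],\quad0\le j\le2.
\end{equation}
By Lemma~\ref{lem:shells}, interpolation, and Bernstein,
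\[
\|w_R\|_{\dot H^{2/5}}+\|w_R\|_{\dot H^{3/5}}\lesssim\eps R^{1/10}.
\]
Thus \eqref{rs1} gives $\|w_R^\sharp\|_\infty\lesssim\eps R^{1/10}$, and Bernstein then gives $\|\partial_rw_R^\sharp\|_\infty\lesssim\eps R^{11/10}$. It follows that
\begin{equation}\label{on}
|w_R|\lesssim\eps R^{-9/10}\quad\text{and}\quad|\nabla w_R|\lesssim\eps R^{1/10}\qquad\text{for }|x|\in[R/4,2R].
\end{equation}

Let $W^0:=\T(e^{it\Delta}w)$, which is a free solution. Let $\chi(x):=\varphi(8Bx/R_0)$ and define
\[
W:=(1-\chi)W^0,\qquad\text{so that}\qquad E=[\Delta,\chi]W^0.
\]
Then $W$ has the required support. On the support of $\chi$ we have $t|x|\le R_0/4$, so only \eqref{off} is relevant there. Hence
\begin{equation}\label{inner}
\|\chi W^0\|_{L^\infty_\tau H^1_x}+\|E\|_{L^\infty_\tau H^1_x}\lesssim\eps.
\end{equation}
Summing \eqref{off} and \eqref{on} over $R$ shows that $|W|\lesssim\eps|x|^{-9/10}$ and $|\nabla W|\lesssim\eps|x|^{1/10}$; here the derivative of the phase in $\T$ costs one power of $|x|$. Thus \eqref{Whyp} holds for $\eps$ small.

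We turn to \eqref{Wapprox}. With $G_j:=\T(e^{it\Delta}g_j)$, we have
\[
\T(e^{it\Delta}f)-W=G_0+G_1+\chi W^0.
\]
As $\|\cdot\|_{(1)}\lesssim\|\cdot\|_{H^1}$, the last term is $O(\eps)$ by \eqref{inner}. For the other two we use \eqref{Tnorms}, which converts Sobolev norms of $G_j$ into weighted norms of $g_j$.

By Lemma~\ref{lem:shells} and \eqref{good1},
\[
\|g_0\|_2^2\lesssim\sum_{R\le R_0}Rc_R^2\lesssim\eps^2\ell^{1/3},\qquad\|xg_0\|_2^2\lesssim\eps^2\ell.
\]
Since $g_0$ is supported in $\{|x|\le2L\}$, we have $P_{>L}G_0=0$. Also, $\|G_0\|_3\lesssim\|g_0\|_{\Hc}\lesssim A$.

For $g_1$, we use Lemma~\ref{lem:shells} and the fact that the symbol of $[x,P_{>k}]$ is $O(1/k)$ and supported where $|\xi|\sim k$. These give
\[
\|P_{>k_R}f^R\|_2\lesssim R^{-1/2}c_R,\qquad\|xP_{>k_R}f^R\|_2\lesssim R^{1/2}c_R.
\]
By \eqref{good1} and \eqref{good2}, we deduce
\[
\|g_1\|_2\lesssim\eps,\qquad\|\min\{|x|,L\}g_1\|_2\lesssim\eps\ell^{1/2}.
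\]
Decomposing into dyadic shells $|x|\sim R'$ and using Young's inequality, we also get
\[
\||x|^{1/2}g_1\|_2^2\lesssim\sum_{R'}\Big(\sum_{R>R_0}c_R\min\{R/R',R'/R\}^{1/2}\Big)^2\lesssim\eps^2.
\]
In particular, $\|G_1\|_3\lesssim\|G_1\|_{\Hc}\lesssim\eps$.

These estimates show that, for $G_0$ and $G_1$, all entries in \eqref{norm} with $t=1$ are $O(\eps)$, except possibly the third. For the third we use
\[
\|P_{\le L}G_j\|_4^2\lesssim\|G_j\|_3\|\nabla P_{\le L}G_j\|_2\lesssim A\eps\ell^{1/2}.
\]
Taking $\eps$ small depending on $A$ proves \eqref{Wapprox}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Global existence and scattering}
We first iterate Proposition~\ref{prop:pc} for smooth data.

\begin{proposition}\label{prop:apriori}
Let $f$ and $(\ell,L)$ be as in Lemma~\ref{lem:W}, and suppose in addition that
\begin{equation}\label{late}
\|e^{it\Delta}f\|_{L^8_tL^4_x([\ell^2,\infty)\times\R^3)}<\beta_0/2.
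\end{equation}
Then the solution to \eqref{nls} with $u(1)=e^{i\Delta}f$ obeys
\[
\|u\|_{L^8_tL^4_x([1,\infty)\times\R^3)}\lesssim\ell^{1/4}.
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:lwp}, $u$ is global and regular. Let
\[
\mathcal N:=\T(u-e^{it\Delta}f),
\]
so that $\mathcal N(-1)=0$. We claim that if $T=B^j\le\ell^2$ with $j\ge0$, and if $\|\mathcal N(-1/T)\|_{(T)}\le1/2$, then
\begin{equation}\label{step}
\big\|\mathcal N\big(-\tfrac1{BT}\big)\big\|_{(BT)}\le\beta\qquad\text{and}\qquad\|u\|_{L^8_tL^4_x([T,BT]\times\R^3)}\lesssim(\ell/\sqrt T)^{1/4}.
\end{equation}

Suppose first that $T=1$. Take $W$ from Lemma~\ref{lem:W} and set
\[
V:=\T u-W=\mathcal N+[\T(e^{it\Delta}f)-W].
\]
By \eqref{pcnls}, $V$ solves the equation in Proposition~\ref{prop:pc}. By \eqref{Wapprox}, $\|V(-1)\|_{(1)}\le1$. That proposition, \eqref{Wapprox}, and \eqref{compare} give
\[
\|\mathcal N(-1/B)\|_{(B)}\le C_0B^{-1/6}+B^{-1/6}=\beta.
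\]
The second part of \eqref{step} follows from the $L^8_\tau L^4_x$-bound on $V+W$ and \eqref{Tnorms}.

For general $T$, we apply \eqref{scaling} with $\lambda=\sqrt T$, which is a power of $2$ in $[1,\ell]$. This replaces $c_R$ by $c_{\lambda R}$. The pair $(\ell/\lambda,L/\lambda)$ is $\eps$-good for the rescaled data: \eqref{gap} persists, \eqref{good2} is invariant, and the left side of \eqref{good1} can only decrease. Moreover, the norm $\|\lambda^{-2}G(\cdot/\lambda)\|_{(t)}$ formed with $(\ell/\lambda,L/\lambda)$ equals the norm $\|G\|_{(\lambda^2t)}$ formed with $(\ell,L)$. Thus \eqref{step} follows from the case $T=1$.

Now let $T$ be the first power of $B$ that exceeds $\ell^2$. By induction and summation of a geometric series,
\[
\|u\|_{L^8_tL^4_x([1,T]\times\R^3)}\lesssim\ell^{1/4},
\]
and $G:=\mathcal N(-1/T)$ satisfies $\|G\|_{(T)}\le\beta$. Since $\ell\le T^{1/2}$,
\[
\|G\|_{\Hc}\le\|G\|_2^{1/2}\|\nabla G_{\le L}\|_2^{1/2}+\|G_{>L}\|_{\Hc}\le\beta(\ell T)^{1/3}+\beta T^{1/2}\le2\beta T^{1/2}.
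\]
The free solution $n(t):=e^{i(t-T)\Delta}u(T)-e^{it\Delta}f$ has $\T n(\tau)=e^{i(\tau+1/T)\Delta}G$. By \eqref{Tnorms} and Strichartz,
\[
\int_T^\infty\|n(t)\|_4^8\,dt=\int_{-1/T}^0|\tau|^4\|\T n(\tau)\|_4^8\,d\tau\le CT^{-4}\|G\|_{\Hc}^8\le C'\beta^8,
\]
with absolute constants. By \eqref{late} and our choice of $\beta$, Lemma~\ref{lem:84}(ii) applies on $[T,\infty)$. This completes the proof.
\end{proof}

Let $u_0\in\Hc$ be radial. We translate time so that $u(1)=u_0$, and we put $f:=e^{-i\Delta}u_0$ and $A:=\|f\|_{\Hc}+1$. Choose $\eps$ as in Lemma~\ref{lem:W}. By Lemma~\ref{lem:pigeon}, there is an $\eps$-good pair $(\ell,L)$ with $\ell$ so large that \eqref{late} holds.

With this pair fixed, \eqref{good1}, \eqref{good2}, and \eqref{late} are open conditions on $f\in\Hc$. Proposition~\ref{prop:apriori} therefore applies, with the same $\ell$, to a sequence of radial $C_c^\infty$ functions converging to $f$. By continuous dependence, the $L^8_tL^4_x$-norm of $u$ on its forward lifespan is $O(\ell^{1/4})$. Lemma~\ref{lem:84}(i) and Theorem~\ref{thm:lwp} now show that $u$ is global and scatters forward in time. Time reversal gives the same conclusion backward in time. In particular, \emph{every radial solution belongs to $L^8_tL^4_x(\R\times\R^3)$.}

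\subsection{The uniform bound}
It remains to prove \eqref{mainbound}, which we do by the method of Keraani \cite{Ker}. By Lemma~\ref{lem:84}(i), it suffices to show the following: if $u_n$ are radial solutions with $u_n(0)$ bounded in $\Hc$, then a subsequence is bounded in $L^8_tL^4_x(\R\times\R^3)$.

We use the linear profile decomposition in $\Hc$ \cite{KM,Ker,Shao}. For radial sequences it states that, along a subsequence, there are radial $\phi^j\in\Hc$, scales $\lambda_n^j>0$, and times $t_n^j$ such that for each $J$,
\[
u_n(0,x)=\sum_{j=1}^J\lambda_n^j\big(e^{it_n^j\Delta}\phi^j\big)(\lambda_n^jx)+r_n^J(x),
\]
and the following properties hold.
\begin{itemize}
\item For each $j$, either $t_n^j\equiv0$ or $t_n^j\to\pm\infty$.
\item $\sum_j\|\phi^j\|_{\Hc}^2<\infty$ and $\lim_{J\to\infty}\limsup_{n\to\infty}\|e^{it\Delta}r_n^J\|_{L^8_tL^4_x}=0$.
\item For $j\ne k$, $|\log(\lambda_n^j/\lambda_n^k)|+|t_n^j-(\lambda_n^j/\lambda_n^k)^2t_n^k|\to\infty$.
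\end{itemize}

By Theorem~\ref{thm:lwp}, there are radial solutions $v^j$ with $\|v^j(t_n^j)-e^{it_n^j\Delta}\phi^j\|_{\Hc}\to0$. We have just shown that each is global and lies in $L^8_tL^4_x$. All but finitely many are covered by the small-data theory, so
\[
\sigma^2:=\sum_j\|v^j\|_{L^8_tL^4_x}^2<\infty.
\]
Define
\[
v_n^j(t,x):=\lambda_n^jv^j\big((\lambda_n^j)^2t+t_n^j,\lambda_n^jx\big),\qquad\tilde u_n^J:=\sum_{j=1}^Jv_n^j+e^{it\Delta}r_n^J.
\]
Approximating each $v^j$ by functions in $C_c^\infty(\R\times\R^3)$, we see that $v_n^jv_n^k\to0$ in $L^4_tL^2_x$ for $j\ne k$. Expanding the square and the cube of the sum, we obtain
\begin{gather*}
\limsup_{J\to\infty}\limsup_{n\to\infty}\|\tilde u_n^J\|_{L^8_tL^4_x}\le\sigma,\\
\lim_{J\to\infty}\limsup_{n\to\infty}\|(i\partial_t+\Delta)\tilde u_n^J-F(\tilde u_n^J)\|_{L^{8/3}_tL^{4/3}_x}=0.
\end{gather*}
Also, $\tilde u_n^J(0)-u_n(0)\to0$ in $\Hc$ for each $J$. Taking $J$ large, Lemma~\ref{lem:84}(iii) gives $\|u_n\|_{L^8_tL^4_x}\le\sigma+2$ for all large $n$. This completes the proof of Theorem~\ref{thm:main}.\qed

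\end{document}
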